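\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\swapnumbers
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Que}[Thm]{Question}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fpb}{\overline{\mathbb{F}}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Fr}{\mathsf{F}}
\newcommand{\Ve}{\mathsf{V}}

\begin{document}
\title{Supersingular Calabi-Yau manifolds which are not uniruled}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
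A uniruled Calabi-Yau manifold in positive characteristic is supersingular, that is, its Artin-Mazur formal group has infinite height. We show that the converse, which is the higher dimensional analogue of Artin's unirationality conjecture for $K3$ surfaces, fails in every dimension $n\geq 3$ and every characteristic $p>0$. The counterexamples are simply connected and lift to characteristic zero. For odd $p$ they are of Kummer type. The proof rests on an obstruction to uniruledness which applies even when all zero-cycles of degree zero are torsion.
\end{abstract}

\maketitle

\section{Introduction}

A $K3$ surface in positive characteristic can be unirational only if it is supersingular. A conjecture of M.\ Artin \cite{Ar}, A.\ Rudakov, I.\ Shafarevich and T.\ Shioda predicts the converse. It holds in characteristic $2$ \cite{RS} and for Kummer surfaces \cite{Sh}, and H.\ Zou \cite{Zo} has recently proved it for Artin invariant at most $9$.

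A Calabi-Yau manifold of any dimension is called \emph{supersingular} if its Artin-Mazur formal group \cite{AM} has infinite height. By \cite{Yo} this means that it is not quasi-$F$-split. M.\ Hirokado \cite[Thm.~1.3]{Hi} showed that uniruled Calabi-Yau manifolds are supersingular. The converse in higher dimensions is recorded as an open problem in \cite[\S 2.4]{Ta}. One has to exclude \'etale quotients of abelian varieties, which contain no rational curves, so the problem is the following:

\begin{Que}\label{question}
Is every simply connected supersingular Calabi-Yau manifold of dimension $n\geq 3$ uniruled?
\end{Que}

Several constructions support a positive answer. Among the unirational examples are Hirokado's threefold \cite{Hi}, fibre products of quasi-elliptic surfaces \cite{HIS}, and the Kummer type manifolds of D.\ Burek \cite{Bu}. The last ones come from the construction of S.\ Cynk and K.\ Hulek \cite{CH} and an argument of T.\ Katsura and M.\ Sch\"utt \cite{KS}, and exist in all dimensions for odd $p\not\equiv 1\pmod{12}$.

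In this paper we show that the answer is negative in every dimension and characteristic.

\begin{Thm}\label{main}
Let $L\neq\Fpb$ be an algebraically closed field of characteristic $p>0$ and let $n\geq 3$. There exists a simply connected supersingular Calabi-Yau manifold $Y$ of dimension $n$ over $L$ which is not uniruled, and which lifts to the ring of Witt vectors $W(L)$.

If $p$ is odd, we can take for $Y$ a crepant resolution of a quotient of a product of $n$ elliptic curves by $(\ZZ/2\ZZ)^{n-1}$, with $\CH_0(Y_\Omega)\otimes\QQ=\QQ$ for every algebraically closed field $\Omega\supset L$.
\end{Thm}

For example, let $p$ be odd, let $y^2=g(x)$ be a supersingular elliptic curve over $\Fpb$ and let $s$ be transcendental over $\Fpb$. For $n=3$ our manifold is birational to
\[ y_1^2=(1-t)\,g(x_1),\qquad y_2^2=t(t-s)\,g(x_2). \]
It is a double cover of $y^2=t(1-t)(t-s)g(x_1)g(x_2)$, which is a unirational Cynk-Hulek threefold (Theorem \ref{unirat}).

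Earlier proofs that a variety with trivial canonical bundle in characteristic $p$ is not uniruled rest on Frobenius slopes or on $F$-splitting \cite{Es,Hi,RW,PZ}, and do not apply to supersingular manifolds. B.\ Church \cite{Ch} found simply connected supersingular surfaces which are not unirational, but these are of general type.

Our manifolds are fibre products over $\PP^1$, as in the construction of C.\ Schoen \cite{Sc}. We let such a fibre product break into two components and follow a rational curve through a point which tends to the generic point of their intersection. The correspondence argument of S.\ Bloch and V.\ Srinivas \cite{BS}, in the form with slopes due to H.\ Esnault \cite{Es}, gives no information on the fibre product. We apply it instead to each component of the limit curve, one factor at a time. It shows that a certain finite forest attached to this curve has no leaves, which is absurd.

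Section \ref{constr} contains the constructions and Section \ref{curves} the criterion for non-uniruledness. In Section \ref{height} we compute the height and prove Theorem \ref{main}, apart from the statement on zero-cycles. That statement is proved in Section \ref{uni}, where we compare our manifolds with those of Cynk and Hulek.

\section{Kummer type manifolds and fibre products}\label{constr}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. A \emph{manifold} is a smooth connected projective variety. A manifold $X$ of dimension $n\geq1$ is \emph{Calabi-Yau} if $\omega_X\simeq\OO_X$ and $H^j(X,\OO_X)=0$ for $0<j<n$.

We write $H^j(X)$ for crystalline cohomology tensored with $\QQ$, and $H^j(X)^{<1}$ for its part with Frobenius slopes less than $1$. We shall use the following standard facts.
\begin{enumerate}[\upshape (C1)]
\item $H^*$ is a Weil cohomology theory \cite{KM,GM}, and it commutes with extension of the algebraically closed ground field. Pull-back by a surjective morphism of manifolds is injective. The slopes of $H^j(X)$ are at least $\max(0,j-\dim X)$. Push-forward by $X'\to X$ raises slopes by $\dim X-\dim X'$.
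\item The hard Lefschetz theorem holds. Over $\Fpb$, which suffices for Theorem \ref{main}, this is in \cite{KM}. The general case follows by specialisation.
\item $H^j(X)^{<1}\simeq H^j(X,W\OO_X)\otimes\QQ$ \cite[II.3.5]{Il}. In particular this space vanishes if $H^j(X,\OO_X)=0$.
\item The height $h$ of a Calabi-Yau $n$-fold $X$ is finite if and only if $H^n(X)^{<1}\neq0$, and then this space has the single slope $1-1/h$ \cite{AM}. Moreover $h$ is the least $r$ such that Frobenius is non-zero on $H^n(X,W_r\OO_X)$, and $h=\infty$ if there is no such $r$ \cite[Thm.~2.1]{GK}.
\end{enumerate}

\subsection{Fibre products}

\begin{Def}
A \emph{pencil} is a surjective morphism $f\colon V\to\PP^1$ from a manifold of dimension $m+1\geq2$ such that the scheme $F=f^{-1}(0)$ is a manifold. It is a \emph{Calabi-Yau pencil} if $\omega_V\simeq f^*\OO(-1)$ and $H^j(V,\OO_V)=0$ for all $j>0$.
\end{Def}

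A pencil has connected fibres and finitely many critical values. Every smooth fibre $F'$ of a Calabi-Yau pencil is a Calabi-Yau $m$-fold, by adjunction, Serre duality and the sequence
\begin{equation}\label{seq} 0\to\omega_V\to\OO_V\to\OO_{F'}\to0. \end{equation}

Let $f_i\colon V_i\to\PP^1$ ($i=1,2$) be pencils over $k$, with $F_i=f_i^{-1}(0)$ of dimension $m_i$. Let $L\supset k$ be algebraically closed and let $s\in L\setminus k$. We put
\[ Y_s:=\{f_1f_2=s\}\subset (V_1\times V_2)_L,\qquad n:=\dim Y_s=m_1+m_2+1 . \]
More precisely, $Y_s$ is the fibre product of the morphisms $f_1$ and $s/f_2$ to $\PP^1_L$.

\begin{Lem}\label{cy}
$Y_s$ is a manifold. If both pencils are Calabi-Yau pencils, then $Y_s$ is a Calabi-Yau manifold.
\end{Lem}

\begin{proof}
The critical values of $f_i$ lie in $\PP^1(k)\setminus\{0\}$. Since $s\notin k$, at each point of $Y_s$ at least one of $f_1,f_2$ is smooth, so $Y_s$ is smooth. It is connected because $Y_s\to (V_2)_L$ has connected fibres. For Calabi-Yau pencils, $Y_s$ is an anticanonical divisor in a manifold whose structure sheaf has no higher cohomology, and we argue as in \eqref{seq}.
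\end{proof}

\subsection{Cynk-Hulek manifolds}\label{CHman}
In the rest of this section $p$ is odd. Let $Z_1,Z_2$ be manifolds with involutions $\iota_1,\iota_2$ whose fixed loci are non-empty smooth divisors. We denote by $Z_1\star Z_2$ the quotient by $\iota_1\times\iota_2$ of the blow-up of $Z_1\times Z_2$ along the fixed locus of $\iota_1\times\iota_2$. It is a crepant resolution of $(Z_1\times Z_2)/(\iota_1\times\iota_2)$, and $\id\times\iota_2$ induces an involution of it whose fixed locus is again a non-empty smooth divisor. This is the construction of \cite[Prop.~2.1]{CH}. It is checked in the charts $(u^2,v/u)$ and $(u/v,v^2)$, where $u,v$ are anti-invariant local equations of the fixed divisors, and it only requires that $2$ be invertible. The $\iota_1\times\iota_2$-invariant part of $H^*(Z_1\times Z_2,\OO)$ equals $H^*(Z_1\star Z_2,\OO)$, and the invariant part of $H^*(Z_1\times Z_2)$ embeds into $H^*(Z_1\star Z_2)$.

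For elliptic curves $E_j\colon y_j^2=g_j(x_j)$ with the involutions $-1$ we put
\[ X(E_1,\ldots,E_m):=(\cdots(E_1\star E_2)\star\cdots)\star E_m . \]
By induction this is a Calabi-Yau manifold birational to $y^2=g_1(x_1)\cdots g_m(x_m)$. Its involution $y\mapsto-y$ acts by $-1$ on the canonical form, on $H^m(\OO)$ and on the subspace $H^1(E_1)\otimes\cdots\otimes H^1(E_m)$ of $H^m$. If exactly $r$ of the curves are supersingular, the least slope of this subspace is $r/2$. So (C4) gives:

\begin{Lem}\label{CHheight}
$X(E_1,\ldots,E_m)$ has height $1$ if all $E_j$ are ordinary, and height $2$ if exactly one of them is supersingular.
\end{Lem}

\subsection{Twisted Kummer type manifolds}\label{twisted}

\begin{Lem}\label{kpencil}
Let $F=X(E_1,\ldots,E_m)$ and $V=F\star\PP^1$, where $\PP^1$ carries the involution $w\mapsto-w$. Then $V$ is rational, and $f=1-w^2\colon V\to\PP^1$ is a Calabi-Yau pencil whose smooth fibres are isomorphic to $F$. For $m=1$ it has a section.
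\end{Lem}

\begin{proof}
The fibres over $1$ and $\infty$ are non-reduced and all the others are copies of $F$. The space $H^{j}(F\times\PP^1,\OO)$ has no invariants for $j>0$. If $\omega$ is a canonical form on $F$, then $\omega\wedge dw/(1-w^2)$ is invariant, has no zeros and has simple poles along $w=\pm1$. As the resolution is crepant, $\omega_V\simeq f^*\OO(-1)$. The function field of $V$ is $k(x_1,\ldots,x_m,w/y)$. For $m=1$ the origin of $E_1$ gives a section.
\end{proof}

Take the pencils of Lemma \ref{kpencil} with
\begin{equation}\label{blocks} F_1=X(E_1,\ldots,E_a),\qquad F_2=X(E_{a+1},\ldots,E_{n-1}),\qquad 1\leq a\leq n-2. \end{equation}
Then $Y_s$ is of Kummer type. Indeed, consider the smooth curve of genus one
\[ C_s:=\{(1-w_1^2)(1-w_2^2)=s\}\subset\PP^1\times\PP^1 . \]
Let $(\epsilon_1,\ldots,\epsilon_{n-1})\in G:=\{\pm1\}^{n-1}$ act on $A:=E_1\times\cdots\times E_{n-1}\times C_s$ by $\epsilon_j$ on $E_j$ and by
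\[ (w_1,w_2)\mapsto(\epsilon_1\cdots\epsilon_a\,w_1,\ \epsilon_{a+1}\cdots\epsilon_{n-1}\,w_2) \]
on $C_s$. By construction there is a birational morphism $Y_s\to A/G$, and it is crepant because both canonical classes are trivial. For $n=3$ this is the known description of special Schoen threefolds as orbifolds (cf.\ \cite{DW}).

Each of the sign changes $w_i\mapsto-w_i$ has fixed points on $C_s$, while their product $\tau$ has none and is a translation. With $t=1-w_1^2$ and $y=tw_1w_2$, the quotient $C_s/\tau$ is the Legendre curve $y^2=t(1-t)(t-s)$. Hence $Y_s$ has a rational map of degree $2$ onto $X(E_1,\ldots,E_{n-1},C_s/\tau)$.

\section{Rational curves on $Y_s$}\label{curves}

For a pencil $f\colon V\to\PP^1$ with $\dim F=m$ and inclusion $e\colon F\to V$, consider the condition
\begin{equation}\label{star} \text{there exists } 0\neq\gamma\in H^m(F)^{<1}\text{ with } e_*\gamma=0 \text{ in } H^{m+2}(V). \tag{$*$} \end{equation}
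It is preserved by extension of the algebraically closed ground field.

\begin{Thm}\label{criterion}
If both pencils $f_1,f_2$ satisfy \eqref{star} and $s\notin k$, then $Y_s$ is not uniruled.
\end{Thm}

The slopes of the two classes $\gamma$ may add up to $1$ or more. For this reason the theorem will apply to supersingular manifolds.

\subsection{Preliminaries}
Let $K\supset k$ be algebraically closed. We call a point $x\in F(K)$ \emph{generic over $k$} if it lies on no proper subvariety of $F$ defined over $k$. In the next two lemmas $f\colon V\to\PP^1$ is a pencil over $k$ satisfying \eqref{star}. The first one follows the method of \cite{BS,Es}.

\begin{Lem}\label{cycles}
Let $x_0,\ldots,x_r\in F(K)$, where $x_0$ is generic over $k$ and $x_1,\ldots,x_r$ are not. If $\sum a_j[x_j]=e^*\zeta$ in $\CH_0(F_K)$ for some $\zeta\in\CH_1(V_K)$ and $a_j\in\ZZ$, then $a_0=0$.
\end{Lem}

\begin{proof}
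The points, the cycle $\zeta$ and the relation are defined over a finitely generated extension of $k$. By de Jong's theorem \cite{dJ}, after a finite extension this is the function field of a manifold $B$ over $k$ on which the $x_j$ become morphisms $x_j\colon B\to F$. The morphism $x_0$ is surjective and the others are not. Let $\Gamma_j$ be the graph of $x_j$ and let $Z$ be the closure of $\zeta$ in $B\times V$. Then
\[ (\id\times e)^*Z=\sum a_j\Gamma_j+\Delta\qquad\text{in }\CH^m(B\times F), \]
where no component of $\Delta$ dominates $B$. For a cycle $\Gamma$ on $B\times F$ put $\Gamma^*\gamma=\pr_{B*}([\Gamma]\cup\pr_F^*\gamma)$. By the projection formula the left hand side sends $\gamma$ to $\pr_{B*}([Z]\cup\pr_V^*e_*\gamma)=0$. Hence
\begin{equation}\label{relation} \sum a_j\,x_j^*\gamma+\Delta^*\gamma=0\qquad\text{in }H^m(B). \end{equation}

Let $j\geq1$. After composition with a surjection from a manifold onto $B$, the morphism $x_j$ factors through a smooth alteration $F'$ of its image. Since $\dim F'<m$, we have $H^m(F')^{<1}=0$. Therefore $x_j^*\gamma=0$.

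Each component of $\Delta$ has a non-zero multiple which is pushed forward from $B'\times F$, where $B'$ is a smooth alteration of the image of this component in $B$. As $\dim B'<\dim B$, the class $\Delta^*\gamma$ lies in the part of $H^m(B)$ with slopes at least $1$.

So the part of \eqref{relation} with slopes less than $1$ reads $a_0x_0^*\gamma=0$. Since $x_0^*$ is injective, $a_0=0$.
\end{proof}

\begin{Lem}\label{leaf}\leavevmode
\begin{enumerate}[\upshape (i)]
\item If the image of $g\colon\PP^1_K\to F_K$ contains a point generic over $k$, then $g$ is constant.
\item Suppose that $g\colon\PP^1_K\to V_K$ does not factor through $F_K$ and sends some $c\in\PP^1(K)$ to a point of $F$ generic over $k$. Then it also sends some $c'\neq c$ to a point of $F$ generic over $k$.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) Let $g(c)$ be generic. If $g$ is not constant, some point $g(c')$ lies on an ample divisor defined over $k$. The relation $[g(c)]-[g(c')]=0$ contradicts Lemma \ref{cycles} with $\zeta=0$.

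(ii) Apply Lemma \ref{cycles} to $\zeta=g_*[\PP^1]$. The class $e^*\zeta$ is the sum of the points $g(c')$ for $c'\in g^{-1}(F)$, with positive multiplicities.
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}
Suppose that $Y_s$ is uniruled. Then it is uniruled over every algebraically closed field containing $k(s)$, and over such a field every point of $Y_s$ lies on a rational curve \cite[IV.1]{Ko}. Put $D:=F_1\times F_2$.

\smallskip
\emph{Step 1: the limit curve.} Let $K$ be an algebraic closure of $k(D)$ and let $x=(x_1,x_2)\in D(K)$ be the tautological generic point. Embed $k(s)$ into $K((\pi))$ by $s\mapsto\pi^2$. Since $f_i$ is smooth along $F_i$, the point $x_i$ lifts to $\tilde x_i\in V_i(K[[\pi]])$ with $f_i(\tilde x_i)=\pi$. Then $(\tilde x_1,\tilde x_2)$ is a point of $Y_s$.

Over some finite extension of $K((\pi))$ there is a non-constant morphism $\PP^1\to Y_s$ which sends a rational point to $(\tilde x_1,\tilde x_2)$. Let $R$ be the valuation ring of this extension. Its residue field is $K$. Blowing up closed points of $\PP^1_R$ finitely many times \cite[Thm.~9.2.7]{Liu}, we obtain a regular surface $\mathcal C$ and an $R$-morphism
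\[ \phi\colon\mathcal C\to(V_1\times V_2)_R . \]
The reduced special fibre $C_0$ of $\mathcal C$ is a nodal tree of projective lines over $K$. Let $\phi_0\colon C_0\to(V_1\times V_2)_K$ be the restriction of $\phi$. It is not constant, because the pull-back of an ample line bundle has the same positive degree on both fibres of $\mathcal C$. Its image contains $x$. Since $s$ specialises to $0$, the image lies in
\[ (F_1\times V_2)\cup(V_1\times F_2), \]
and these two components intersect in $D$.

\smallskip
\emph{Step 2: a forest.} By a \emph{cluster} we mean a connected component $N$ of $\phi_0^{-1}(D)$ such that $\phi_0(N)$ contains a point of $D$ generic over $k$. There is at least one cluster. By Lemma \ref{leaf}(i), applied to both projections, a morphism $\PP^1_K\to D_K$ whose image contains a generic point is constant. So $\phi_0$ maps each cluster to a single generic point of $D$. In particular no cluster equals $C_0$.

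By a \emph{branch} we mean an irreducible component of $C_0$ which is not mapped into $D$ and which meets a cluster. Let $\mathcal G$ be the graph whose vertices are the clusters and the branches, with one edge between a cluster $N$ and a branch $C$ for each point of $N\cap C$.

The graph $\mathcal G$ is a forest. To see this, mark the nodes of $C_0$ and the points where a branch meets a cluster. The incidence graph of components and marked points is a tree. The components and marked points contained in a given cluster span a subtree, and these subtrees are disjoint. Contracting each of them to a vertex, we get a tree which contains $\mathcal G$.

A finite non-empty forest has a vertex of degree at most $1$. We shall show that $\mathcal G$ has none.

\smallskip
\emph{Step 3: every cluster $N$ has degree at least $2$.} On a neighbourhood of $N$ in $\mathcal C$ the functions $t_i=f_i\circ\pr_i\circ\phi$ are regular, vanish on $N$ and satisfy $t_1t_2=\pi^2$. So on this neighbourhood the divisor of $t_1$ is effective and supported on $C_0$, and its support contains $N$.

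Suppose that all components of this divisor which meet $N$ are contained in $N$. Then $N$ is the support of a non-zero effective vertical divisor which is principal near $N$, and hence has self-intersection zero. By Zariski's lemma \cite[Thm.~9.1.23]{Liu} we get $N=C_0$, which is impossible.

Therefore some component $C\not\subset N$ of $C_0$ meets $N$ and is mapped into $F_1\times V_2$. It is not mapped into $D$, since $N$ is a connected component of $\phi_0^{-1}(D)$. Thus $C$ is a branch. Using $t_2$ we find in the same way a branch $C'$ which meets $N$ and is mapped into $V_1\times F_2$. As neither is mapped into $D$, we have $C\neq C'$.

\smallskip
\emph{Step 4: every branch $C$ has degree at least $2$.} By symmetry we may assume that $\phi_0(C)\subset V_1\times F_2$. Let $c\in C$ lie in a cluster, and write $\phi_0(c)=(y_1,y_2)$. By Lemma \ref{leaf}(i) the projection $C\to (F_2)_K$ is constant, with value $y_2$.

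Let $k'$ be the algebraic closure of $k(y_2)$ in $K$. Counting transcendence degrees, we see that a point $(y,y_2)\in D(K)$ is generic over $k$ if and only if $y\in F_1(K)$ is generic over $k'$. In particular $y_1$ is generic over $k'$. We apply Lemma \ref{leaf}(ii), over the ground field $k'$, to the projection $C\to(V_1)_K$. It gives a point $c'\neq c$ of $C$ with $\phi_0(c')=(y_1',y_2)$, where $y_1'\in F_1(K)$ is generic over $k'$. So $\phi_0(c')$ is a point of $D$ generic over $k$, and $c'$ lies in a cluster. The points $c$ and $c'$ give two edges at $C$.

This contradiction proves the theorem. \qed

\begin{Cor}\label{finite}
Let $f_1,f_2$ be Calabi-Yau pencils such that $F_1$ and $F_2$ have finite height. Then $Y_s$ is not uniruled for $s\notin k$.
\end{Cor}

\begin{proof}
We check \eqref{star} for such a pencil $f\colon V\to\PP^1$. By (C4) the space $H^m(F)^{<1}$ is non-zero, and its image under $e_*$ has slopes less than $2$. Since $H^m(V,\OO_V)=0$, the slopes of $H^m(V)$ are at least $1$ by (C3). As $\dim V=m+1$, the hard Lefschetz theorem shows that the slopes of $H^{m+2}(V)$ are at least $2$. Hence $e_*$ vanishes on $H^m(F)^{<1}$.
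\end{proof}

\section{Supersingular Calabi-Yau manifolds}\label{height}

\begin{Thm}\label{ss}
Let $f_1,f_2$ be Calabi-Yau pencils over $k$ and let $s\notin k$. Assume that:
\begin{enumerate}[\upshape (1)]
\item all smooth fibres of $f_1$ and $f_2$ have height at least $2$,
\item $F_1$ and $F_2$ have finite height,
\item $V_1$ and $V_2$ are rational, $\dim V_1=2$ and $f_1$ has a section.
\end{enumerate}
Then $Y_s$ is a simply connected supersingular Calabi-Yau manifold which is not uniruled.
\end{Thm}

In view of Lemma \ref{cy} and Corollary \ref{finite}, the theorem follows from the next two propositions. The first is a relative version of the fact that a product of two non-ordinary Calabi-Yau manifolds is not quasi-$F$-split (cf.\ \cite{KTY}).

\begin{Pro}
Under assumption \textup{(1)} the manifold $Y_s$ is supersingular.
\end{Pro}

\begin{proof}
Let $U_i\subset\PP^1_k$ be a non-empty affine open set over which $f_i$ is smooth. The $\OO(U_i)$-module $H^{m_i}(f_i^{-1}U_i,\OO)$ is invertible and commutes with base change. Frobenius acts on it by zero, since it does so on every closed fibre by (1) and (C4). This remains true after extending $k$ to $L$ and shrinking $U_i$.

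Write $Y=Y_s$ and let $q\colon Y\to\PP^1_L$ be the morphism $f_1=s/f_2$. Choose an affine open cover $\PP^1_L=U'\cup U''$ such that $U=U'\cap U''$ is contained in $(U_1)_L$ and in the image of $(U_2)_L$ under $t\mapsto s/t$. Then $q^{-1}U=T_1\times_UT_2$ with $T_i\subset(V_i)_L$ open, and Frobenius is zero on $H^{m_i}(T_i,\OO)$. The fibres of $q$ have dimension $n-1=m_1+m_2$, so the Mayer-Vietoris map
\[ \partial\colon H^{n-1}(q^{-1}U,\OO)=H^{m_1}(T_1,\OO)\otimes_{\OO(U)}H^{m_2}(T_2,\OO)\longrightarrow H^n(Y,\OO) \]
is surjective. Choose $\bar\alpha_i\in H^{m_i}(T_i,\OO)$ such that $\partial(\bar\alpha_1\cup\bar\alpha_2)$ generates the one-dimensional space $H^n(Y,\OO)$.

Fix $r\geq1$ and regard Frobenius $\Fr$ and Verschiebung $\Ve$ as endomorphisms of $W_r\OO$. They satisfy $\Fr\Ve=\Ve\Fr=p$ and $\Ve(a)\Ve(b)=p\Ve(ab)$. If $T$ is a variety with $H^j(T,\OO)=0$ for $j>d$, then the sequence
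\begin{equation}\label{witt} H^d(T,W_r\OO)\xrightarrow{\ \Ve\ }H^d(T,W_r\OO)\longrightarrow H^d(T,\OO)\longrightarrow0 \end{equation}
is exact. Hence $\bar\alpha_i$ lifts to $\alpha_i\in H^{m_i}(T_i,W_r\OO)$, and $\Fr\alpha_i=\Ve\beta_i$ for some $\beta_i$. Put $\xi=\partial(\alpha_1\cup\alpha_2)\in H^n(Y,W_r\OO)$. Then
\[ \Fr\xi=\partial(\Ve\beta_1\cup\Ve\beta_2)=p\eta=\Fr\Ve\eta,\qquad\text{where }\eta=\partial\Ve(\beta_1\cup\beta_2). \]
So $\xi'=\xi-\Ve\eta$ is killed by $\Fr$ and maps to a generator of $H^n(Y,\OO)$. By \eqref{witt} for $Y$, the group $H^n(Y,W_r\OO)$ is generated by the elements $\Ve^j(b\xi')$ with $b\in W_r(L)$ and $0\leq j<r$. All of them are killed by $\Fr$. Since $r$ is arbitrary, $Y$ has infinite height by (C4).
\end{proof}

\begin{Pro}
Under assumptions \textup{(1)} and \textup{(3)} the manifold $Y_s$ is simply connected.
\end{Pro}

\begin{proof}
The surface $V_1$ is a relatively minimal rational elliptic surface with a section. Its Euler number is $12$, so it has a singular fibre. Its smooth fibres are supersingular, so the $j$-invariant is constant and the singular fibres are additive. Additive fibres are simply connected.

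The projection $Y_s\to(V_2)_L$ is a base change of $f_1$ by a surjective morphism. It therefore has a section, and a simply connected fibre over some closed point $v$. Let $Y'\to Y_s$ be a connected finite \'etale cover of degree $d$. It splits over the fibre at $v$, hence over the completed local ring of $v$ \cite[X.2.1]{SGA}, and hence over the geometric generic fibre. It also splits over the section, since the rational manifold $(V_2)_L$ is simply connected.

Thus the generic fibre of $Y'\to(V_2)_L$ has $d$ geometric connected components, and each of them contains a rational point. So this fibre has $d$ connected components. As $Y'$ is irreducible, $d=1$.
\end{proof}

We now construct pencils over $k=\Fpb$ which satisfy the assumptions of Theorem \ref{ss}, with $m_1=1$ and $m_2=n-2$. They will lift to $W(k)$, so that $Y_s$ lifts to $W(L)$ as the divisor $f_1f_2=\tilde s$ for any lift $\tilde s$ of $s$. Taking any $s\in L\setminus\Fpb$, we obtain Theorem \ref{main} except for the statement on zero-cycles, which is Proposition \ref{chow}.

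\subsection{Odd characteristic}
Choose elliptic curves over $\Fpb$ such that $E_1,E_2$ are supersingular and $E_3,\ldots,E_{n-1}$ are ordinary. Put
\[ V_1=E_1\star\PP^1,\qquad V_2=X(E_2,\ldots,E_{n-1})\star\PP^1 . \]
By Lemmas \ref{CHheight} and \ref{kpencil} all smooth fibres of both pencils have height $2$, and assumption (3) holds. The curves lift to $W(k)$ and the construction can be carried out over this ring. The manifold $Y_s$ is of Kummer type by \ref{twisted}.

\subsection{Characteristic $2$}
Let $m\geq1$ and $d=m+2$. Let $\Lambda$ be the space of forms of degree $d$ in $x_1,\ldots,x_d$ in which the monomial $x_1\cdots x_d$ does not occur. It contains all monomials $x_i^{d-1}x_j$, so it is very ample. By Bertini's theorem a general member of $\Lambda$ is smooth and two general members meet transversally.

\begin{Lem}
Every smooth member of $\Lambda$ has height at least $2$, and a general member has height $2$.
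\end{Lem}

\begin{proof}
Let $P\in\Lambda$ be smooth, and lift it to a form $\tilde P$ over $W(k)$ in which $x_1\cdots x_d$ does not occur. By Stienstra's theorem \cite[Thm.~1]{St}, the formal group of $\tilde P=0$ has logarithm $\sum_{r\geq1} b_rz^r/r$, where $b_r$ is the coefficient of $(x_1\cdots x_d)^{r-1}$ in $\tilde P^{r-1}$. Here $b_2=0$. So the first two Hazewinkel parameters of its $2$-typical form are $v_1=0$ and $v_2=b_4/2$. The height is therefore at least $2$, and it equals $2$ exactly when $b_4/2$ is a unit \cite{Ha}.

Consider three monomials of degree $d$ whose product is $(x_1\cdots x_d)^3$. If two of them are equal, then all exponents of the third are odd, so the third is $x_1\cdots x_d$. Hence
\[ b_4=6\sum c_\lambda c_\mu c_\nu, \]
where $c_\lambda$ is the coefficient of the monomial $\lambda$ in $\tilde P$, and the sum runs over the sets $\{\lambda,\mu,\nu\}$ of three distinct monomials in $\Lambda$ with this product. One such set consists of $x_i^3x_4\cdots x_d$ for $i=1,2,3$. So $b_4/2$ reduces modulo $2$ to a non-zero polynomial in the coefficients of $P$.
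\end{proof}

Take general $P_0,P_1\in\Lambda$, let $V$ be the blow-up of $\PP^{d-1}$ along $P_0=P_1=0$ and let $f=P_0/P_1$. Then $V$ is rational and $f$ is a Calabi-Yau pencil which lifts to $W(k)$. Its smooth fibres have height at least $2$, and $F$ has height $2$. For $m=1$ the exceptional curves are sections. The pencils obtained for $m=1$ and $m=n-2$ satisfy the assumptions of Theorem \ref{ss}.

\section{Unirational Calabi-Yau manifolds}\label{uni}

In this section $p$ is odd. For the untwisted manifolds of \ref{CHman} the answer to Question \ref{question} is positive. The case $n=2$ of the following theorem is due to Shioda \cite{Sh}. It also shows that the restriction $p\not\equiv1\pmod{12}$ of \cite{Bu} is not needed for the existence of unirational Calabi-Yau manifolds.

\begin{Thm}\label{unirat}
For $X=X(E_1,\ldots,E_n)$ with $n\geq2$ the following are equivalent:
\begin{enumerate}[\upshape (i)]
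\item $X$ is unirational,
\item $X$ is uniruled,
\item $X$ is supersingular,
\item at least two of the curves $E_j$ are supersingular.
\end{enumerate}
\end{Thm}

\begin{proof}
Clearly (i) implies (ii). Hirokado's theorem shows that (ii) implies (iii), and Lemma \ref{CHheight} shows that (iii) implies (iv).

Assume that $E_1$ and $E_2$ are supersingular. The curve $H\colon y^2=z^p-z$ has genus $(p-1)/2$ and is dominated by the Hermitian curve $v^{p+1}=z^p-z$. So its Jacobian is isogenous to a product of supersingular elliptic curves \cite{SK}, and it surjects onto $E_1$ and $E_2$. Composing with the Abel-Jacobi map based at infinity, we get non-constant morphisms $H\to E_1$ and $H\to E_2$ which carry $y\mapsto-y$ to $-1$. Hence $X$ is dominated by the hypersurface
\[ y^2=(z_1^p-z_1)(z_2^p-z_2)\,h,\qquad h=g_3(x_3)\cdots g_n(x_n). \]
With $u=y/(z_1^p-z_1)$ and $c=u^2/h$, this equation becomes
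\[ z_2^p-z_2=c\,(z_1^p-z_1). \]
Put $\theta=z_2-c^{1/p}z_1$. Then $\theta^p=z_2-cz_1$, and since $c$ is not constant,
\[ z_1=\frac{\theta^p-\theta}{c^{1/p}-c},\qquad z_2=\theta+c^{1/p}z_1 . \]
So the function field of the hypersurface is contained in $k(\theta,u^{1/p},x_3^{1/p},\ldots,x_n^{1/p})$. This field has $n$ generators and transcendence degree $n$, so it is purely transcendental.
\end{proof}

For the twisted manifolds, uniruledness depends on the position of the supersingular factors as well as on their number.

\begin{Cor}
The manifold $Y_s$ attached to \eqref{blocks}, with $s\notin k$, is uniruled if and only if one of the lists $E_1,\ldots,E_a$ and $E_{a+1},\ldots,E_{n-1}$ contains two supersingular curves.
\end{Cor}

\begin{proof}
If one list contains two supersingular curves, then the general fibre $F_1\times F_2$ of $Y_s\to\PP^1$ is uniruled by Theorem \ref{unirat}. Otherwise Lemma \ref{CHheight} and Corollary \ref{finite} apply.
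\end{proof}

Zero-cycles do not detect this difference.

\begin{Pro}\label{chow}
Let $Y_s$ be attached to \eqref{blocks}. If at least two of the curves $E_1,\ldots,E_{n-1}$ are supersingular, then $\CH_0(Y_s)\otimes\QQ=\QQ$ over every algebraically closed field $\Omega\supset L$.
\end{Pro}

\begin{proof}
We work over $\Omega$, with rational coefficients, and put $E_n=C_s$. The graph of the rational map $A\dashrightarrow Y_s$ gives a $G$-invariant surjection $\CH_0(A)\to\CH_0(Y_s)$, and $\CH_0(A)$ is a quotient of $\bigotimes_{j=1}^n\CH_0(E_j)$. As a $G$-module, $\CH_0(E_j)=\QQ\oplus M_j$, where $M_j$ is the part of degree zero. The group $G$ acts on $M_j$ by $\epsilon_j$, where $\epsilon_n=\epsilon_1\cdots\epsilon_{n-1}$. Taking coinvariants, we see that $\CH_0(Y_s)$ is spanned by the images of $\QQ$ and of $M_1\otimes\cdots\otimes M_n$.

Let $E_i,E_j$ be supersingular with $i\neq j$, and let $\alpha\in M_i$, $\beta\in M_j$. The class $\alpha\times\beta$ has degree zero and lies in
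\[ \CH_0(E_i\times E_j)^{\pm1}=\CH_0\big((E_i\times E_j)/\pm1\big) \]
\cite[Ex.~1.7.6]{Fu}. This space equals $\QQ$ because the Kummer surface is unirational. So $\alpha\times\beta=0$, and the image of $M_1\otimes\cdots\otimes M_n$ vanishes.
\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{Rem}
Some condition on $s$ is necessary. The threefold of the introduction has the Calabi-Yau model $Y_s$ for every $s\neq0,1$. If the Legendre curve $C_s/\tau$ is supersingular, then $Y_s$ is covered by surfaces birational to the Kummer surface of $E_1\times C_s$, so it is uniruled.

Our argument does not decide Question \ref{question} over $\Fpb$. It also leaves open the variant in which all slopes of $H^j$ are required to equal $j/2$, and the remaining case of Artin's conjecture, that of $K3$ surfaces of Artin invariant $10$.
\end{Rem}

\end{document}
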